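\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\def\T{\mathbb T}
\def\D{\mathbb D}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\eps{\varepsilon}
\def\dbar{\bar\partial}
\def\Err{\mathcal E}
\def\J{\mathcal J}
\def\M{\mathcal M}

\title{Optimal rates of convergence in Cardy's formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how fast the crossing probabilities of critical percolation on the hexagonal lattice approach Cardy's formula. For mesh $\delta$ the error is $O(\delta)$ in rectangles, $O(\delta\log\frac1\delta)$ in smooth domains and $O(\sqrt\delta)$ in arbitrary lattice domains. All three bounds are attained. For the Hex board we also identify the term of order $\delta$.
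\end{abstract}

\maketitle

\section{Introduction}

Cardy's formula \cite{Cardy92} gives the limit, as the mesh $\delta$ tends to zero, of the probability that critical percolation crosses a quadrilateral. Smirnov \cite{Smirnov} proved it on the hexagonal lattice. Shorter proofs were found by Beffara \cite{Beffara} and by Khristoforov and Smirnov \cite{KhS}, whose observable we use. The formula has also been announced for Voronoi percolation \cite{OpenAI}, but here we stay on the hexagonal lattice.

The proofs in \cite{Smirnov,Beffara,KhS} rely on compactness and give no speed of convergence. Schramm \cite{Schramm} asked for estimates of this kind. Mendelson, Nachmias and Watson \cite{MNW} bounded the error by $O(\delta^c)$ in piecewise analytic domains. Their exponent is any $c<2/3$ for a rectangle, any $c<1/3$ for an analytic boundary, and any $c<1/6$ in general. Independently, Binder, Chayes and Lei \cite{BCL} obtained an unspecified power for domains whose boundary has dimension less than two. Power rates were later proved for interfaces \cite{Richards} and for arm probabilities \cite{DGLZ}. To our knowledge the exponents of \cite{MNW} have not been improved, although simulations suggest that the error in a rectangle has order $\delta$ and comes from an effective shift of the boundary \cite{Ziff}.

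In this article we find the optimal rates. The threshold $2/3$ above is the three-arm exponent, and to pass it we need a cancellation between three-arm events. The error in the Cauchy--Riemann equation for the observable turns out to be governed by a quantity of spin two. The winding of the three arms makes such a quantity decay with an exponent greater than one. Then the bulk of the domain is negligible, and the rate is decided at the boundary.

\subsection{Percolation model}
The mesh $\delta$ of the hexagonal lattice is the distance between the centers of adjacent faces. A \emph{hexagonal domain} is a bounded simply connected union of faces. Its faces are colored blue or yellow by independent fair coins, and $X\leftrightarrow Y$ means that a blue path of faces joins $X$ to $Y$.

We put marked points at \emph{convex} boundary vertices, that is, those lying on only one face of the domain. Every boundary point has such a vertex within five edges on either side, so other conventions reduce to this one by monotonicity.

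Let $\tau=e^{2\pi i/3}$ and let $\T$ be the triangle with vertices $1,\tau,\tau^2$. For a domain $\Omega$ with boundary points $u_1,\dots,u_4$ in counterclockwise order, let $\varphi\colon\Omega\to\T$ be the conformal map with $\varphi(u_j)=\tau^j$ for $j=1,2,3$. Cardy's value and, for hexagonal $\Omega$, the crossing probability are
\[
\Pi(\Omega)=\frac{1-\varphi(u_4)}{1-\tau},\qquad
P(\Omega)=\PP[\partial_{u_1u_2}\Omega\leftrightarrow\partial_{u_3u_4}\Omega].
\]
A hexagonal domain $\Omega^\delta$ \emph{approximates} a Jordan domain $\Omega^\bullet$ with constant $C_0$ if some orientation-preserving homeomorphism between their boundaries matches the marked points and moves no point by more than $C_0\delta$.

\begin{theorem}\label{T1}
Let $\Omega^\bullet$ be bounded by finitely many $C^2$ arcs meeting at interior angles in $(0,2\pi)$. Let $\pi\gamma$ be the largest of the angles at the four marked points, the angle at a smooth point being $\pi$. If $\Omega^\delta$ approximates $\Omega^\bullet$ with constant $C_0$ and $\delta<1/2$, then
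\[
|P(\Omega^\delta)-\Pi(\Omega^\bullet)|\le C\Err,\qquad
\Err=\begin{cases}\delta,&\gamma<1,\\ \delta\log(1/\delta),&\gamma=1,\\ \delta^{1/\gamma},&\gamma>1,\end{cases}
\]
where $C$ depends only on the marked domain $\Omega^\bullet$ and on $C_0$. For suitable approximations the error is at least $c\Err$ in every rectangle, in the disc, and in every domain with $\gamma>1$.
\end{theorem}

\begin{theorem}\label{T2}
There is an absolute constant $C$ with the following property. For every hexagonal domain $\Omega$ with four marked points, writing $\Pi=\Pi(\Omega)$ and $R=\dist(\varphi^{-1}(0),\partial\Omega)$,
\[
|P(\Omega)-\Pi|\le \frac{C}{\Pi^2(1-\Pi)^2}\sqrt{\frac\delta R}.
\]
The order $\sqrt{\delta/R}$ cannot be improved.
\end{theorem}

\begin{theorem}\label{T3}
Let $P_{n,k}$ be the probability that the Hex board with $k$ rows of $n$ faces is crossed from the first row to the last. Let $\Pi(a)$ be Cardy's value for the crossing between the sides of length $a$ of the $60^\circ$ parallelogram with sides $a$ and $1$. For every $\alpha<7/6$, uniformly for $n/k$ in compact subsets of $(0,\infty)$,
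\[
P_{n,k}=\Pi\Big(\frac{n+1}{k+1}\Big)+O(n^{-\alpha}).
\]
\end{theorem}

In particular $P_{ak,k}=\Pi(a)+(1-a)\Pi'(a)/k+o(1/k)$. We do not expect the exponent $7/6$ to be optimal. Theorems \ref{T1} and \ref{T2} use only that it exceeds one.

\subsection{Loop representation}
We follow \cite{KhS}. Choose an even number of \emph{disorders}, each a mid-edge or a convex boundary vertex of $\Omega$. A \emph{loop configuration} is a set $\xi$ of half-edges whose degree is odd exactly at the disorders. We take $\xi$ uniformly at random. It consists of loops and of \emph{strands}, which link the disorders in pairs. If all disorders lie on the boundary, $\xi$ is the set of interfaces of a uniform coloring, with the exterior color changing at each disorder.

Since $\xi$ is uniform on an affine space over $\mathbb Z/2$, the following properties hold. Moving a disorder within a connected set of faces amounts to adding a path modulo $2$, and does not change the law of $\xi$ outside this set. The probability that a strand begins with a given path does not depend on the other disorders, provided they remain connected to its tip when the path is deleted.

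Finally, suppose that we follow some strands from the boundary, revealing the three edges at each vertex passed. Call a face \emph{unexplored} if none of its edges is revealed. A component of unexplored faces is a hexagonal domain, attached to the other unrevealed edges only by bridges. The states of these bridges are forced by parity. So the conditional law in the component is again uniform, with new disorders at convex vertices.

\subsection{Known results}
Besides the Koebe and Beurling estimates and the BK inequality, we use the following facts.

\begin{itemize}
\item[(K1)] (RSW.) An annulus with radii $\delta\le r<R$ is crossed with probability at most $C(r/R)^c$. Consequently, if a connected set of faces and a boundary arc containing an edge are at extremal distance $L$ in a hexagonal domain, then they are connected with probability $o(1)$ as $L\to\infty$, uniformly in the domain. Indeed, by length--area they are separated by a curve of some length $\ell\ge c\delta$, while every path joining them has diameter at least $c\sqrt L\,\ell$; compare \cite{KS}.
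\item[(K2)] If uniformly bounded hexagonal domains converge in the Carath\'eodory sense as $\delta\to0$, with four distinct limiting marked points, then $P-\Pi\to0$ \cite[Theorem 1]{KhS}.
\item[(K3)] The probability of four crossings of alternating colors in an annulus with radii $R$ and $\Lambda R$ is $\Lambda^{-5/4+o(1)}$ when first $R/\delta\to\infty$ and then $\Lambda\to\infty$ \cite{SW}.
\item[(K4)] In approximations of a domain with analytic boundary, the interface between two boundary points converges in law to chordal SLE$_6$ \cite{CN}, together with its driving function \cite{KS}. Until it separates a given inner point from its target, this curve is a time change of radial SLE$_6$ \cite{LSW}.
\end{itemize}

We fix $\alpha\in(1,7/6)$. The letters $c,C$ denote positive constants that may change from line to line.

\section{Discrete holomorphicity}

Let $u_1,u_2,u_3$ be marked, with indices taken modulo $3$, and let $\partial_j$ be the closed boundary arc opposite to $u_j$. Put a fourth disorder at a mid-edge $z$, and set $H(\xi)=\tau^j$ if $z$ is linked to $u_j$. The \emph{observable} is $F(z)=\E[H]$. By \cite[Lemma 4]{KhS}, at every vertex $v$ of degree three
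\begin{equation}\label{holo}
\sum_{z\sim v}(z-v)F(z)=0 .
\end{equation}
We extend $F$ as a constant to the rhombus spanned by each edge and the centers of its two faces.

Let $\Gamma_j$ be the percolation interface from $u_j$, stopped at its first vertex on $\partial_j$. For $z\in\partial_j$ the strand from $u_j$ begins as $\Gamma_j$, and the endpoint of $\Gamma_j$ determines the links. Hence
\[
F(z)=\tau^{j+1}+(\tau^{j+2}-\tau^{j+1})\,\PP[\Gamma_j\text{ ends between }u_{j+1}\text{ and }z].
\]
So $F$ maps $\partial\Omega$ monotonically into $\partial\T$. Its increments, measured along $\partial\T$, are $\sqrt3\,\nu$, where $\nu$ is the sum of the laws of the endpoints of $\Gamma_1,\Gamma_2,\Gamma_3$. The two edges at $u_4$ carry the same value $F(u_4)$, and
\[
P(\Omega)=\frac{1-F(u_4)}{1-\tau}.
\]

\begin{definition}
The \emph{defect} at a face with center $x$ and mid-edges $z_k=x+\frac\delta2e^{\pi ik/3}$ is
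\[
f(x)=\sum_{k=0}^5\tau^kF(z_k).
\]
\end{definition}

\begin{lemma}[Summation by parts]\label{parts}
Let $G$ be supported in a disc of radius $r\ge\delta$, with $|\nabla^kG|\le r^{-k}$ for $k\le3$. If \eqref{holo} holds in the $3\delta$-neighborhood $N$ of this disc, then
\[
\Big|\int F\,\dbar G\,dA\Big|\le C\,\frac{\delta^2}{r}\Big(\osc_NF+\sum_{x\in N}|f(x)|\Big).
\]
\end{lemma}

\begin{proof}
Subtracting a constant, assume $|F|\le\osc_NF$. Multiply \eqref{holo} by $G(v)$ and sum over $v$. If $z\pm e_z$ are the ends of the edge at $z$, we get $\sum_zF(z)e_z\,(G(z+e_z)-G(z-e_z))=0$. By Taylor's formula,
\[
\sum_zF(z)\dbar G(z)=-\sum_zF(z)\frac{e_z^2}{|e_z|^2}\,\partial G(z)+O(r^{-1}\osc_N F).
\]
At $z=z_k$ we have $-e_z^2/|e_z|^2=\tau^k$. Also, $\partial G(z)$ is the average of $\partial G$ at the centers of the two adjacent faces, up to $O(\delta^2r^{-3})$. So the right side equals $\frac12\sum_xf(x)\partial G(x)+O(r^{-1}\osc_NF)$. Multiply by the area of a rhombus. Rhombi are centrally symmetric, so passing to the integral costs $O(\delta^2r^{-1}\osc_NF)$.
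\end{proof}

For a connected set $U$ of faces, put the fourth disorder in $U$, and let $p(U)$ be the probability that the strands from $u_1,u_2,u_3$ all reach $U$. If they do not, two of the $u_j$ are linked outside $U$, and $H$ does not change when $z$ moves in $U$. Hence
\begin{equation}\label{osc}
\osc_UF\le2p(U).
\end{equation}
Let $B_R(x)$ be the union of the faces at graph distance at most $R$ from the face $x$. The next two estimates are proved in Section \ref{apriori}. The second is the main new ingredient.

\begin{lemma}\label{hit}
Let $U$ be a connected set of faces with an edge on $\partial\Omega$, and let $I$ be a boundary arc such that $\PP[U\leftrightarrow\partial\Omega\setminus I]\le1/4$. Then $p(U)\le2\nu(I)$.
\end{lemma}

\begin{proposition}[Decay of the defect]\label{decay}
If $B_R(x)\subset\Omega$ and $R\ge1$, then
\[
|f(x)|\le C_\alpha R^{-\alpha}\,p(B_R(x)).
\]
\end{proposition}

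\section{The boundary value problem}\label{bvp}

We transfer $F$ to the unit disc $\D$. For $w\in\D$, let $I_w\subset\partial\D$ be the arc of length $K_0(1-|w|)$ centered at $w/|w|$, or the whole circle if this length exceeds $1$.

\begin{definition}
A \emph{chart} with constant $K_0$ consists of a conformal map $\psi$ of $\D$ and an orientation-preserving homeomorphism $\chi\colon\partial\D\to\partial\Omega$ with $\chi(\tau^j)=u_j$, subject to the following condition. Put $r(w)=\dist(\psi(w),\partial\psi(\D))$. Whenever $r(w)\ge K_0\delta$, the disc $B(\psi(w),r(w)/2)$ is covered by a set $U$ that satisfies the assumptions of Lemma \ref{hit} with $I=\chi(I_w)$.
\end{definition}

In this section constants depend only on $K_0$ and $\alpha$. We pull $\nu$ back to the circle by $\chi$ and put $F_\partial=F\circ\chi$. Let $\Phi\colon\D\to\T$ be the conformal map fixing each $\tau^j$, so that $\Phi'(w)=c(1-w^3)^{-2/3}$. Write $\sigma(w)=|1-w^3|$.

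The map $\Theta=\Phi^{-1}\circ F_\partial$ is monotone and preserves the three arcs between the points $\tau^j$. We want to bound its displacement $\Delta(x)=|\Theta(x)-x|$. Here distances on the circle are arc lengths, and at a jump we take the larger one-sided value. Let $y=\pm|F_\partial-\Phi|$, with the plus sign where $\Theta(x)$ is ahead of $x$. The size of the mesh near $x\in\partial\D$, as seen in the disc, is measured by
\[
m(x)=\int_0^1\mu((1-\rho)x)\,d\rho,\qquad \mu(w)=\min\{1,\delta/r(w)\}^\alpha .
\]
As in \cite{MNW}, we use a Cauchy kernel adapted to the boundary conditions.

\begin{lemma}\label{key}
Let $J$ be an arc avoiding the points $\tau^j$. Let $b\ge0$ be a smooth function of integral one supported in $J$, with $|b'|\le C|J|^{-2}$. Then
\begin{equation}\label{keyeq}
\Big|\int_J b\,y\,\sigma^{-1/3}\Big|\le C\int_{\partial\D}\frac{m(x)\,\nu(dx)}{(\dist(x,J)+|J|)\,(\sigma(x)+m(x))^{1/3}} .
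\end{equation}
\end{lemma}

\begin{proof}
Parametrize the circle by $e^{it}$, with $J$ inside the range of $t$, and set
\[
S(w)=\int b(t)\frac{e^{it/2}\,dt}{e^{it}-w},\qquad \kappa(w)=S(w)(1-w^3)^{-1/3}.
\]
Then $|\kappa(w)|\le C\hat\kappa(w)$, where $\hat\kappa(w)=(\dist(w,J)+|J|)^{-1}\sigma(w)^{-1/3}$. Plemelj's formula gives $\operatorname{Re}(e^{it/2}S(e^{it}))=\pi b(t)$.

On the circle $F_\partial-\Phi=y\,iw\Phi'/|\Phi'|$. Therefore $(F_\partial-\Phi)\kappa\,dw=\pm i\,y\,\sigma^{-1/3}e^{it/2}S\,dt$, with a constant sign on each of the three arcs. Since $\oint\Phi\kappa\,dw=0$,
\begin{equation}\label{plemelj}
\operatorname{Im}\oint F_\partial\,\kappa\,dw=\pm\pi\int_Jb\,y\,\sigma^{-1/3}.
\end{equation}

Define $\tilde F(w)=F(\psi(w))$ if $r(w)\ge K_0\delta$, and $\tilde F(w)=F_\partial(w/|w|)$ otherwise. In both cases $|\tilde F(w)-F_\partial(w/|w|)|\le C\nu(I_w)$, by \eqref{osc} and Lemma \ref{hit}.

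Take a smooth Whitney partition of unity $\{\zeta_Q\}$ in $\D$. Its boxes $Q$ have small fixed hyperbolic size, and the sum over each generation is a radial function. Let $w_Q$ be the center of $Q$, let $\rho_Q=1-|w_Q|$, and let $I_Q=\bigcup_{w\in Q}I_w$. Summing generation by generation gives
\[
\oint F_\partial\,\kappa\,dw=-2i\sum_Q\int\tilde F\,\dbar(\zeta_Q\kappa)\,dA .
\]
We claim that
\begin{equation}\label{box}
\Big|\int\tilde F\,\dbar(\zeta_Q\kappa)\,dA\Big|\le C\rho_Q\,\hat\kappa(w_Q)\,\mu(w_Q)\,\nu(I_Q).
\end{equation}
If $r=r(w_Q)\le C\delta$, this follows from $\osc_Q\tilde F\le C\nu(I_Q)$. Otherwise the integral equals $\int F\dbar G\,dA$ with $G=(\zeta_Q\kappa/\psi')\circ\psi^{-1}$. By Koebe's theorem $|\nabla^kG|\le C\hat\kappa(w_Q)\rho_Q\,r^{-1-k}$. Proposition \ref{decay} and Lemma \ref{hit} give $|f|\le C(\delta/r)^\alpha\nu(I_Q)$ near the support of $G$. Now Lemma \ref{parts} yields \eqref{box}, because $\alpha<2$.

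For $x\in I_Q$, the values of $\hat\kappa$ and $\mu$ at $w_Q$ are comparable to those at $(1-\rho_Q)x$. So the sum of the bounds \eqref{box} is at most
\[
C\int\frac{\nu(dx)}{\dist(x,J)+|J|}\int_0^1\frac{\mu((1-\rho)x)}{(\sigma(x)+\rho)^{1/3}}\,d\rho .
\]
As $0\le\mu\le1$, the inner integral is at most $\int_0^{m(x)}(\sigma(x)+\rho)^{-1/3}d\rho\le Cm(x)(\sigma(x)+m(x))^{-1/3}$.
\end{proof}

The measure $\nu$ is itself controlled by $\Delta$, so \eqref{keyeq} can be bootstrapped. For a positive function $\eps$ on the circle, put
\[
m_\eps(x)=\sup_{|x'-x|\le\eps(x)}m(x'),\qquad
\J_\eps(d)=\int_{\partial\D}\frac{m_\eps(x)\,|dx|}{|x-d|+\eps(d)} .
\]

\begin{proposition}\label{boot}
There is $c_0>0$ such that the following holds. Let $\eps\colon\partial\D\to(0,1]$ be $\frac1{10}$-Lipschitz and attain its minimum at each $\tau^j$. Suppose that $\J_{\eps+E}\le c_0(\eps+E)$ everywhere, for every constant $E\in[0,3]$. Then $\Delta\le\eps$.
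\end{proposition}

\begin{proof}
Let $E\in[0,3]$ be minimal with $\Delta\le e:=\eps+E$. It suffices to prove $\Delta\le e/2$, as this forces $E=0$.

Suppose that $\Delta(d)>e(d)/2$, say with $\Theta(d)$ ahead of $d$. Let $J$ consist of the points ahead of $d$ by between $e(d)/8$ and $e(d)/4$, and put $s=\sigma(d)+e(d)$. By monotonicity $y\ge c\,e(d)s^{-2/3}$ on $J$. So the left side of \eqref{keyeq} is at least $c\,e(d)/s$.

To bound the right side, divide the circle into arcs $I$ on which $c\,e\le|I|\le e$. Write $\sigma_I=\min_I\sigma$ and $m_I=\sup_Im$. Since $\Delta\le e$,
\[
\nu(I)\le C|I|(\sigma_I+|I|)^{-2/3}.
\]
An arc with $\sigma_I\ge|I|$ therefore contributes at most
\[
\frac{C|I|m_I}{\sigma_I\,(\dist(I,d)+e(d))}\le\frac{C|I|m_I}{s}\Big(\frac1{\sigma_I}+\frac1{\dist(I,d)+e(d)}\Big).
\]
These terms sum to at most $Cs^{-1}\big(\J_e(d)+\sum_j\J_e(\tau^j)\big)\le Cc_0\,e(d)/s$.

There are boundedly many other arcs. Each lies within $Ce(\tau^j)$ of some $\tau^j$, so that $m_I\le C\J_e(\tau^j)\le Cc_0e(\tau^j)$. It contributes at most $C|I|^{1/3}m_I^{2/3}/s\le Cc_0^{2/3}e(d)/s$. For small $c_0$ this contradicts the lower bound.
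\end{proof}

\section{Theorem \ref{T1}: the piecewise smooth case}

\begin{proof}[Proof of the upper bound]
We may assume that $\delta$ is small. Let $\psi\colon\D\to\Omega^\bullet$ send $\tau^j$ to the $j$-th marked point, and let $d$ be the preimage of the fourth. Write $\M=\{1,\tau,\tau^2,d\}$. Let $\chi$ be $\psi$ followed by the approximating homeomorphism.

This is a chart. Indeed, take for $U$ the component of $\psi(w)$ among the faces meeting the closed disc of radius $r(w)+C_0\delta$ around it. By (K1), with probability at least $3/4$ no blue path from $U$ travels distance $Cr(w)$. Since $\Omega^\bullet$ is a quasidisc, the boundary points within that distance lie in $\chi(I_w)$ if $K_0$ is large.

Let $c_i$ be the preimages of the corners, with angles $\pi\gamma_i$. Then $|\psi'(w)|\asymp\prod_i|w-c_i|^{\gamma_i-1}$ \cite[Chapter 3]{Pom}, and $r(w)\asymp(1-|w|)|\psi'(w)|$. Since $\alpha>1$, integration gives $m\le C(m^0+\sum_{\gamma_i>1}m^i)$, where
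\[
m^0(x)=\begin{cases}\delta\,(\dist(x,\M)+\delta)^a,&\gamma<1,\\ \delta,&\gamma\ge1,\end{cases}
\qquad
m^i(x)=\delta\,(|x-c_i|+s_i)^{1-\gamma_i}\mathbf 1_{|x-c_i|<a}.
\]
Here $s_i=\delta^{1/\gamma_i}=o(\sqrt\delta)$, and $a>0$ is small and fixed. We apply Proposition \ref{boot} with a large constant $K$ and
\[
\eps(x)=\min\big\{\sqrt\delta,\ K\Err+\tfrac1{10}\dist(x,\M)\big\}.
\]
Put $e=\eps+E$. We estimate the contribution of each term to $\J_e(x_0)$.

The term $m^0$ contributes at most $C\delta\log(1/\delta)$. This is at most $C\Err$ if $\gamma\ge1$, and it is $o(e(x_0))$ if $\eps(x_0)=\sqrt\delta$. In the remaining case $\gamma<1$ and $e(x_0)\ge\dist(x_0,\M)/10$. Then $m^0_e(x)\le C\delta(|x-x_0|+e(x_0))^a$, and the contribution is at most $C\delta$.

For a reflex corner,
\[
m^i_e(x)\le s_i\mathbf 1_{|x-c_i|\le3e(c_i)}+C\delta(|x-c_i|+s_i)^{1-\gamma_i}\mathbf 1_{|x-c_i|<2a}.
\]
If $c_i\in\M$ or $|x_0-c_i|\le3a$, then $e(x_0)\ge Ks_i$, and direct integration bounds the contribution by $Cs_i$. Otherwise the contribution is at most $C\int m^i_e\le C\delta+Cs_i(\sqrt\delta+E)\le C\delta+o(E)$.

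Altogether $\J_e\le(C/K+o(1))\,e$. So for large $K$
\begin{equation}\label{smooth}
\Delta(x)\le K\Err+\tfrac1{10}\dist(x,\M).
\end{equation}
It remains to note that $|P(\Omega^\delta)-\Pi(\Omega^\bullet)|\le C\Delta(d)$.
\end{proof}

\begin{proof}[Proof of the lower bounds]
Let $L$ be a large constant. For a rectangle, approximate the rectangle that is longer by $L\delta$. Its Cardy value differs from the original one by at least $cL\delta$. The upper bound holds for it with a constant independent of $L$, so the error is at least $(cL-C)\delta$.

If $\gamma>1$, we may assume by duality that the largest angle is at $u_4$. Let $d'$ be ahead of $d$ by $2(K+1)\Err$, and move the fourth marked point of $\Omega^\delta$ to the first convex vertex after $\chi(d')$. This is a displacement by $O(\delta)$. By \eqref{smooth}, $\Theta(d')$ is ahead of $d$ by at least $\Err$.

For the disc, with marked points $\tau,\tau^2,1,d$, consider
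\[
\psi_\delta(w)=w\big(1+iL\delta\log(1+L^2\delta-w/d)\big).
\]
We have $|\psi_\delta'-1|\le2/L$ for small $\delta$. Approximate $\psi_\delta(\D)$, with marked points $\psi_\delta(\tau^j)$, by a hexagonal domain $\Omega^\delta$. In the chart $\psi_\delta$ we have $m\le C\delta$. Proposition \ref{boot} with constant $\eps$ gives $\Delta\le C\delta\log(1/\delta)$ everywhere, with $C$ independent of $L$.

The boundary of $\psi_\delta(\D)$ is star-shaped and lies within $CL\delta$ of the unit circle, and $\psi_\delta(\tau^j)=\tau^j+O(L\delta)$. So $\Omega^\delta$ also approximates the disc. However, the point $d'$ with $\arg\psi_\delta(d')=\arg d$ lies at distance $(1+o(1))L\delta\log(1/\delta)$ from $d$. Placing the fourth marked point next to $\chi(d')$ gives an error of at least $(cL-C)\delta\log(1/\delta)$.
\end{proof}

\section{Theorem \ref{T2}: the general case}

\begin{proof}[Proof of Theorem \ref{T2}]
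Rescale so that $R=1$; we may assume that $\delta$ is small. Take $\psi=\varphi^{-1}\circ\Phi$, and let $\chi$ be its boundary values.

We first check that this is a chart with an absolute constant. The preimage of a face has diameter at most $C(1-|w'|)$, where $w'$ is the preimage of its center. This follows from Koebe's theorem and the boundary Harnack principle, since near a face $\Omega$ has one of finitely many shapes. Let $U$ consist of the faces meeting $B(\psi(w),r(w)/2)$, together with the faces met by the image of the radius from $w$ outwards, up to the first one touching $\partial\Omega$. Then $\psi^{-1}(U)$ lies within $C(1-|w|)$ of $w/|w|$, and (K1) applies for large $K_0$.

Put $\lambda_\rho(x)=|\psi'((1-\rho)x)|/\rho$. By Koebe's theorem $\lambda_\rho\ge1/8$ and $r((1-\rho)x)\asymp\rho^2\lambda_\rho(x)$. In particular $m\le C\sqrt\delta$. Let $\eps\le1/2$ be constant, and let $|x'-x|\le\eps$. Koebe's theorem also gives $\lambda_\rho(x')\ge c\lambda_\eps(x)$ for $\rho\le\eps$, and $\lambda_\rho(x')\asymp\lambda_\rho(x)$ for $\rho\ge\eps$. Hence, with $a=1/36$,
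\begin{equation}\label{meps}
m_\eps(x)\le C\sqrt\delta\,\lambda_\eps(x)^{-a}+C\int_\eps^1(\delta/\rho^2)^\alpha\lambda_\rho(x)^{-a}\,d\rho .
\end{equation}

For a univalent $\phi$ with $\phi'(0)=1$, Makarov's inequality \cite[Theorem 8.9]{Pom} bounds the mean of $|\log\phi'|^{2n}$ over the circle $|w|=1-\rho$ by $n!\,(36\log\frac1\rho)^n$. Summing the series for $\cosh$, we see that the mean of $|\phi'|^{-a}$ is at most $C\rho^{-18a^2}=C\rho^{-a/2}$. Apply this to the Koebe transform of $\psi$ at $(1-t)d$, where $d\in\partial\D$ and $\rho\le t\le1$. We obtain
\[
\frac1t\int_{|x-d|\le t}\lambda_\rho(x)^{-a}|dx|\le C\,\frac{\rho^a}{|\psi'((1-t)d)|^{a}}\Big(\frac t\rho\Big)^{a/2}\le C\Big(\frac\rho t\Big)^{a/2}.
\]
Summing over dyadic $t$ gives $\int\lambda_\rho(x)^{-a}(|x-d|+\rho)^{-1}|dx|\le C$. So \eqref{meps} implies
\[
\J_\eps\le C\sqrt\delta+C\int_\eps^1\Big(\frac\delta{\rho^2}\Big)^\alpha\frac\rho\eps\,d\rho\le C\sqrt\delta+C\eps\Big(\frac\delta{\eps^2}\Big)^\alpha .
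\]
For $\eps\ge1/2$ we simply have $\J_\eps\le C\sqrt\delta$. Thus $\J_\eps\le c_0\eps$ for every constant $\eps\ge K\sqrt\delta$, and Proposition \ref{boot} gives $\Delta\le K\sqrt\delta$.

For $d=\psi^{-1}(u_4)$ we conclude that $|P-\Pi|\le C\sigma(d)^{-2/3}\sqrt\delta$. Since $\sigma(d)\asymp\Pi^3(1-\Pi)^3$, this is the stated bound.

To see that it is sharp, remove a radial row of faces from a discretized disc. Remove one more face next to the tip, so that two adjacent convex vertices appear there. These two choices of $u_4$ give the same $P$. The edge between them has harmonic measure of order $\sqrt\delta$, so the two values of $\Pi$ differ by at least $c\sqrt\delta$.
\end{proof}

\section{Theorem \ref{T3}: the Hex board}

\begin{proof}[Proof of Theorem \ref{T3}]
Scale the board $\Omega$ to unit size, so that $\delta\asymp1/n$. Let $\Omega^\bullet$ be the parallelogram whose sides pass through the centers of the faces surrounding $\Omega$. Its sides have lengths $(n+1)\delta$ and $(k+1)\delta$, and its angles are $\pi\gamma_i$ with $\gamma_i\le2/3$. Use the chart from the proof of Theorem \ref{T1}. By \eqref{smooth}, for $\rho\ge\delta$ the $\rho$-neighborhood of a point of $\M$ has
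\begin{equation}\label{mass}
\nu\text{-mass at most }C\rho^{1/3}\text{ at }\tau^j,\qquad\text{and at most }C\rho\text{ at }d .
\end{equation}

Away from the four vertices, a mid-edge $z\in\partial\Omega^\bullet$ lies on the edge sticking out of a convex vertex $v$ of $\Omega$. Define $F(z)$ as the common value of $F$ on the other two edges at $v$. Then \eqref{holo} holds at $v$, and $F(z)$ lies on a side of $\T$. So we can extend $F$ across each side of $\Omega^\bullet$ by Schwarz reflection, and \eqref{holo} is preserved.

Except within $O(\delta)$ of the four vertices, choose $\chi$ so that $F_\partial$ is the boundary value of $F\circ\psi$, and take $\tilde F=F\circ\psi$ in the proof of Lemma \ref{key}. The bound \eqref{box} remains true, because the rhombi meeting at a point of $\partial\Omega^\bullet$ carry only the boundary values on the two sides of that point.

Let $J$ be an arc of length $\delta^{7/6}$ with an endpoint at $d$. For a smooth cutoff $\zeta$, put
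\[
\Xi(\zeta)=\operatorname{Im}\Big(\oint F_\partial\,\zeta\kappa\,dw-2i\int\tilde F\,\dbar(\zeta\kappa)\,dA\Big).
\]
This is additive in $\zeta$, and $\Xi(1)$ is the quantity \eqref{plemelj}. By Stokes' formula, $\Xi$ does not change if we subtract $\Phi$ from both $\tilde F$ and $F_\partial$.

Let $\zeta_0$ be a cutoff, radial in $\Omega^\bullet$, to the neighborhoods of the vertices of radii $C\delta^{\gamma_i}$. In the disc these have size of order $\delta$. The proof of Lemma \ref{key} bounds $\Xi(\zeta_0)$ by the right side of \eqref{keyeq}, with $\nu$ restricted to the $C\delta$-neighborhood of $\M$, and with $m$ replaced by $\int_0^{C\delta}\mu\,d\rho$. In this region $r\ge c\rho\,\delta^{-1/3}$, so the last integral is at most $C\delta^{4/3}$. By \eqref{mass},
\[
|\Xi(\zeta_0)|\le C\delta^{1/3}\delta^{8/9}+C\delta\cdot\delta^{4/3}/|J|\le C\delta^{7/6}.
\]

Split $1-\zeta_0$ into cutoffs $\zeta$, boundedly many at each dyadic distance $r$ from each vertex. Each is supported in a disc of radius comparable to $r$, which either lies inside $\Omega^\bullet$ or is centered on a side. In the second case we take $\zeta$ symmetric about the side. Put $\rho=r^{1/\gamma_i}$, and let $I$ be the $C\rho$-neighborhood of the corresponding point of $\M$.

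For an inner disc, $|\Xi(\zeta)|\le C\rho\,\hat\kappa\,(\delta/r)^\alpha\nu(I)$ as in \eqref{box}. Consider a disc centered on a side. There the form $(F_\partial-\Phi)\kappa\,dw$ is real, so the contour integral drops out. Moreover $G=(\zeta\kappa/\psi')\circ\psi^{-1}$ extends by reflection, and $\Xi(\zeta)=-\int F\dbar G\,dA$, the integral being over the whole disc.

By Proposition \ref{decay}, Lemma \ref{hit} and \eqref{osc}, a face $x$ in the $l$-th row from the side has $|f(x)|\le Cl^{-\alpha}\nu(I_x)$. Here $I_x$ is the boundary arc within distance $Cl\delta$ of $x$, and the side itself counts as the first row. In one row these arcs overlap at most $Cl$ times. Hence
\[
\sum_x|f(x)|\le C\nu(I)\sum_{l\le Cr/\delta}l^{1-\alpha}\le C\nu(I)(r/\delta)^{2-\alpha},
\]
and Lemma \ref{parts} gives the same bound as for an inner disc.

By \eqref{mass}, $\hat\kappa\,\nu(I)\le C$. So the cutoffs contribute at most $C\sum_i\sum_rr^{1/\gamma_i}(\delta/r)^\alpha\le C\delta^\alpha$, since $1/\gamma_i\ge3/2>\alpha$. Thus $|\int_Jb\,y\,\sigma^{-1/3}|\le C\delta^\alpha$. Taking $J$ on either side of $d$ and using monotonicity, we get $\Delta(d)\le C\delta^\alpha$.
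\end{proof}

\section{A priori estimates}\label{apriori}

It remains to prove Lemma \ref{hit} and Proposition \ref{decay}. We start with an observation. If the strand from $u_j$ hits $\partial_j$ before reaching $U$, it separates one of the other marked points from $U$, and is then linked to that point. Hence
\begin{equation}\label{reach}
p(U)\le\PP[\Gamma_j\text{ reaches }U],\qquad j=1,2,3 .
\end{equation}

\begin{proof}[Proof of Lemma \ref{hit}]
Say $U$ has an edge on $\partial_3$. The assumption forces all vertices of $U$ on $\partial\Omega$ to lie in $I$. Condition on $\Gamma_3$ up to its first visit to $U$. Continue it by a curve through the faces of $U$ to that edge, obtaining a crosscut. Suppose that the revealed faces are blue on the side of $u_1$ and yellow on the side of $u_2$.

Assume that $\Gamma_3$ ends outside $I$, on the side of $u_1$. The yellow faces along $\Gamma_3$ form a path from the side of $u_2$ to this endpoint, and this path can pass the crosscut only in $U$. After its last visit to $U$ it uses only faces that were not revealed. So this case has conditional probability at most $1/4$. The same holds on the other side. Therefore $\nu(I)\ge\frac12\PP[\Gamma_3\text{ reaches }U]$, and we apply \eqref{reach}.
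\end{proof}

\subsection{Reduction to three strands}
Let $\delta=1$ and $x=0$. Write $B_R=B_R(0)$ and $f_\Omega=f(0)$. Let $\pi_k$ be a path from $z_0$ to $z_k$ along the central face. With the fourth disorder at $z_0$,
\[
f_\Omega=\E[X],\qquad X(\xi)=\sum_{k=0}^5\tau^kH(\xi\oplus\pi_k).
\]
Condition on $\xi$ outside $B_R$. The conditional expectation of $X$ depends only on how this outer configuration links the vertices of $\partial B_R$ to each other and to the $u_j$. It vanishes unless all three strands reach $B_R$.

Let $M(R)$ be the supremum of the modulus of this conditional expectation, over all marked domains $\Omega\supset B_R$ and all outer configurations. Then $M\le6$, $M$ is non-increasing, and
\begin{equation}\label{fM}
|f_\Omega|\le M(R)\,p(B_R).
\end{equation}
We have to show that $M(R)\le CR^{-\alpha}$. Let $M_3(R,R')$ be the supremum of $|f_\Omega|$ over marked domains with $B_R\subset\Omega\subset B_{R'}$.

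\begin{lemma}\label{three}
For every $\Lambda\ge2$ and all large $R$,
\[
M(\Lambda R)\le M_3(R,\Lambda R)+C\Lambda^{-7/6}M(R).
\]
\end{lemma}

\begin{proof}
Fix a configuration outside $B_{\Lambda R}$. Follow each strand entering $B_{\Lambda R}$ until it leaves or reaches $B_R$. An odd number of them reach $B_R$.

If there is only one, or if there are three and two of these are linked from outside, then $X=0$. If there are three and they are linked to $u_1,u_2,u_3$, the conditional expectation of $X$ is $f_V$. Here $V$ is the component of unexplored faces containing $B_R$, marked at the three tips. If there are at least five, we use the bound $M(R)$. It remains to show that this last case has probability at most $C\Lambda^{-7/6}$.

Restrict $\xi$ to the edges between two faces of the annulus $B_{\Lambda R}\setminus B_R$. The restriction is uniform among the unions of disjoint loops and boundary-to-boundary paths with an odd number of crossings. The equally numerous configurations with an even number of crossings are the percolation interfaces.

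We pass from odd to even as in \cite[Lemma 9]{KhS}. Given five crossings, choose four of them. Add modulo $2$ a crossing path that is disjoint from these four and depends only on them. The result is an even configuration with $N\ge4$ crossings, and it has at most $N^4$ preimages. So our probability is at most $\E[N^4;N\ge4]$, computed for percolation. By BK and RSW, $N$ has exponential tails, uniformly in $\Lambda$ and $R$. H\"older's inequality and (K3) finish the proof, since $5/4>7/6$.
\end{proof}

\subsection{Perturbing the domain}
A \emph{state} is a pair $(\psi,\theta)$. Here $\psi$ is bounded and univalent in $\D$, with $\psi(0)=0$ and $\psi'(0)>16$, and $\theta=(\theta_1,\theta_2,\theta_3)$ lists three distinct angles in counterclockwise order. It represents the domain $\psi(\D)$ with three marked prime ends. Let $g=g(\theta)$ be the smallest gap between the angles. Convergence of states is locally uniform convergence of $\psi$ together with convergence of $\theta$.

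An \emph{$\eta$-perturbation} of a state is a domain $\psi(\{\rho e^{it}:\rho<\varrho(t)\})$, where $\varrho\in C^1$, $|\varrho'|<1$ and $1-2\eta<\varrho<1-\eta/2$. Its marked points are required to have arguments $t$ at distance less than $\eta$ from the $\theta_j$.

\begin{lemma}[Stability]\label{stab}
Let $R_n\to\infty$. Let $\Omega_n$ be marked hexagonal domains such that the domains $\Omega_n/R_n$ are uniformly bounded and converge to a state $(\psi,\theta)$. Let $\Omega_n'/R_n$ approximate an $\eta$-perturbation of it, with $\eta\le cg$. Then
\[
|f_{\Omega_n}-f_{\Omega_n'}|\le\Big(\frac{C\eta\log(1/\eta)}{g}+o(1)\Big)M(R_n),
\]
where $c$ and $C$ are absolute.
\end{lemma}

\begin{proof}
We describe subsets of $\Omega_n$ by their images in $\D$ under the uniformizing map. By Beurling's estimate all faces have diameter $o(1)$ there. By Koebe's theorem $B_{R_n}$ lies in $\{|w|<1/2\}$.

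\emph{Elementary moves.} We pass from $\Omega_n$ to $\Omega_n'$ in four stages. First remove the layer between the two boundaries, in pieces of angular size at most $1$, except for three bridges $|t-\theta_j|\le2\eta$. Then slide each marked point along the boundary to the point of $\partial\Omega_n'$ with argument $\theta_j+3\eta$. Then remove the bridges. Finally slide the marked points to their positions in $\Omega_n'$.

This takes a bounded number of moves. Each move either slides one marked point or removes a piece adjacent to just one of the three boundary arcs. It takes place within $C\eta$ of an arc $J\subset\partial\D$ of length at most $1$. It suffices to treat one move.

\emph{Coupling.} Let $U_1\subset U_2$ be simply connected sets of faces approximating the $\frac1{10}$- and $\frac15$-neighborhoods of $J$. The law of $\xi$ outside $U_1$ is the same before and after the move. Reveal $\xi$ outside $U_2$. Follow the strands that enter $U_2$ or start in $U_2\setminus U_1$, until they leave, end, or reach $U_1$.

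Let $N$ be the number of those reaching $U_1$. Up to a bounded number of exceptions, consecutive ones are separated by monochromatic crossings of $U_2\setminus U_1$ of alternating colors. This is a quadrilateral of bounded modulus. So (K2) and BK give $\E N^2\le C$ for large $n$, with an absolute constant.

Let $V$ be the component of unexplored faces containing $U_1$. It has at most $N+3$ disorders, all on its boundary. Use the same colors in $V$ before and after the move. The links in $V$ are determined by the events that two given blue boundary arcs are joined by a blue path. There are at most $(N+3)^2$ such events. Each is a crossing event for a quadrilateral, and each changes monotonically under the move.

If none of these events changes, the links outside $B_{R_n}$ agree, and so do the conditional expectations of $X$. Otherwise these differ by at most $2M(R_n)$. It is therefore enough to prove that each crossing probability changes by at most $C\eta\log(1/\eta)/g+o(1)$, uniformly in $V$.

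\emph{One quadrilateral.} Take any sequence of such quadrilaterals. Let $\omega$ be harmonic measure in $V$, seen from the point at depth $1/20$ below the middle of $J$. Pass to a subsequence along which the quadrilaterals converge with respect to this point. Call a side \emph{near} if it comes within $1/20$ of $J$, and \emph{far} otherwise. The only disorders inside $U_1$ are the $u_j$, so near sides have $\omega\ge cg$.

Suppose first that some side has $\omega\to0$; it is then far. If the event changes, there is a blue crossing on one side of the move and a yellow dual crossing on the other, and both touch the modified region. So the small side is joined to this region by a monochromatic path. This has probability $o(1)$ by (K1).

Otherwise (K2) applies, and we compare Cardy's values. We claim that the harmonic measure of each side changes by a factor $1+O(\eta\log(1/\eta)/g)$. For a slide this is clear, since the swept arc has $\omega\le C\eta$. For a removal, stop Brownian motion at its exit point $W$ from the smaller domain, and then continue it in the larger one.

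For a far side $I$, uniformize the larger domain, sending our base point to $0$. Its Green function is at most that of $\D$, so the removed piece lies within $C\eta$ of the circle. It also lies at distance at least $c$ from $I$. By the formula for the Poisson kernel, the motion continued from this piece hits $I$ with probability at most $C\eta\,\omega(I)$.

For a near side, let $s$ be the distance from $W$ to the nearest disorder. The continued motion exits on a different side with probability at most $C\eta/(\eta+s)$. Also $\PP[s\le t]\le Ct$ for $\eta\le t\le c$, where we count only exits on the removed piece. So $\omega(I)$ changes by at most $C\eta\log(1/\eta)$, which proves the claim.

Finally, Cardy's value is a Lipschitz function of
\[
\log\frac{\sin\pi\omega_1\,\sin\pi\omega_3}{\sin\pi\omega_2\,\sin\pi\omega_4},
\]
where the $\omega_i$ are the harmonic measures of the sides. The required bound follows.
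\end{proof}

\subsection{The winding of three strands}
Fix $R_n\to\infty$ with $M(R_n)>0$. Pass to a subsequence along which $f/M(R_n)$ converges for approximations of each member of a countable $C^1$-dense family of smooth marked domains. Being an $\eta$-perturbation is an open condition. So Lemma \ref{stab} produces a continuous function $h$ on states, with $|h|\le1$, such that
\[
f_{\Omega_n}/M(R_n)\to h(\psi,\theta)
\]
whenever the domains $\Omega_n/R_n$ are uniformly bounded and converge to $(\psi,\theta)$. It has the following properties.
\begin{itemize}
\item[(a)] An $\eta$-perturbation changes $h$ by at most $C\eta\log(1/\eta)/g$. For $\eta>cg$ this is trivial.
\item[(b)] Rotating the marked domain by $\pi/3$ multiplies $h$ by $\tau$. This is true of $f_\Omega$, by its definition.
\item[(c)] $h\to0$ uniformly as $g\to0$. Likewise $f_{\Omega_n}/M(R_n)\to0$ if two marked points merge in the limit. Indeed, if $\Gamma_j$ reaches $B_{R_n}$, monochromatic paths join both arcs at $u_j$ to the faces around $B_{R_n}$. Apply \eqref{fM}, \eqref{reach} and (K1), with $u_j$ an end of the short arc.
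\end{itemize}

\begin{lemma}\label{wind}
For every $\alpha_1<7/6$ we have $|h(\psi,\theta)|\le C\psi'(0)^{-\alpha_1}$, with $C$ depending only on $\alpha_1$.
\end{lemma}

\begin{proof}
\emph{A martingale.} The quantity $f_\Omega$ is a martingale when we follow the strand from $u_j$, as long as the three marked points stay attached to the component of the origin. By (K4), $h$ is a martingale for radial SLE$_6$ grown from $\theta_j$, stopped while $g$ is bounded below and the conformal radius exceeds $16$. This holds first for analytic boundaries, and then for all states by continuity of $h$.

Under this growth $d\theta_j=\sqrt6\,dB$, and $d\theta_k=\cot\frac{\theta_k-\theta_j}2\,ds$ for $k\ne j$. Grow the three curves in turn, for equal short times, and let these times tend to zero. The coefficients are smooth away from collisions, so the angles converge in law to the diffusion
\begin{equation}\label{dyson}
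d\theta_j=\sqrt2\,dB_j+\frac13\sum_{k\ne j}\cot\frac{\theta_j-\theta_k}2\,ds .
\end{equation}
This link between several radial curves and Dyson's Brownian motion goes back to Cardy \cite{Cardy03}; see also \cite{HL}.

The Loewner maps converge as well, to conformal maps $\phi_s$ of $\D$ into $\D$ with $\phi_s(0)=0$ and $\phi_s'(0)=e^{-s}$. Their law depends only on the initial angles. Let $T$ be the first collision time. Using (c), we obtain
\begin{equation}\label{mart}
h(\psi,\theta)=\E[h(\psi\circ\phi_s,\theta(s));\,T>s]\qquad\text{if }e^{-s}\psi'(0)>16 .
\end{equation}

\emph{The gaps.} Let $\mathcal L$ be the generator of \eqref{dyson}, and let $Z=\prod_{j<k}|\sin\frac{\theta_j-\theta_k}2|^{1/3}$. For the three angles of a triangle, the pairwise products of cotangents sum to one. This identity gives
\[
\mathcal LZ=-\tfrac23Z,\qquad |\nabla\log Z|^2=\frac1{18}\sum_{j<k}\sin^{-2}\frac{\theta_j-\theta_k}2-\frac29 .
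\]
Fix $\beta<2/3$ with $\beta+\frac12>\alpha_1$, and fix $q\in(3\beta/2,1)$ with $q>0$. Since $Z\ge cg$,
\[
(\mathcal L+\beta)Z^q=-Z^q\big(\tfrac23q-\beta+q(1-q)|\nabla\log Z|^2\big)\le-c\,g^{q-2}\le-c/g .
\]
It\^o's formula then yields, uniformly in the starting point,
\begin{equation}\label{gaps}
\E\int_0^T\frac{e^{\beta s}\,ds}{g(\theta(s))}\le C,\qquad\text{and hence}\qquad\PP[T>s]\le Ce^{-\beta s}.
\end{equation}

\emph{Comparison with a round disc.} Let $h_t(\theta)=h(e^t\mathrm{id},\theta)$, and let $\psi'(0)=e^t$ with $t$ large. We show that
\begin{equation}\label{round}
|h(\psi,\theta)-h_t(\theta)|\le Ce^{-\alpha_1t}.
\end{equation}
Take $s\in[t-5,t-4]$ and $\eta=Ke^{-s/2}$, with $K$ a large absolute constant. For $|w|\le1-\eta/2$, the growth theorem gives $|\phi_s(w)|\le4/K^2$. The distortion theorem for the class $\Sigma$, applied to $e^{-s}/\phi_s(1/w)$, gives
\[
\frac{|\phi_s(w)|^2}{|\phi_s'(w)|}\le\frac{e^{-s}}{1-|w|^2}\le\frac{2\eta}{K^2}.
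\]
Also $e^{-t}\psi(z)=z+O(z^2)$ for $|z|\le1/2$, with an absolute constant.

By Koebe's theorem it follows that $\psi\circ\phi_s=e^t\phi_s\circ\iota$ on $\{|w|\le1-\eta/2\}$, where $\iota$ is holomorphic and $|\iota(w)-w|\le C\eta/K^2$. Cauchy's estimate gives $|\iota'-1|\le C/K^2$ on $|w|=1-\eta$. So the domain $\psi(\phi_s((1-\eta)\D))$, marked at the angles $\theta(s)$, is an $\eta$-perturbation of both $(\psi\circ\phi_s,\theta(s))$ and $(e^t\phi_s,\theta(s))$.

Apply \eqref{mart} to $\psi$ and to $e^t\mathrm{id}$, use (a), and average over $s$. By \eqref{gaps}, the left side of \eqref{round} is at most $Cte^{-t/2}e^{-\beta t}$. This proves \eqref{round}.

\emph{Spin two.} Let $P_s$ be the semigroup of \eqref{dyson} killed at $T$. Suppose that $v$ is bounded and is multiplied by $\tau$ when all three angles are shifted by $\pi/3$. As a function of a common shift of the angles, $v$ has only Fourier modes $n\equiv2\pmod6$, so $|n|\ge2$.

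The drifts in \eqref{dyson} sum to zero. Hence the mean of the three angles is a Brownian motion of variance $2s/3$, independent of their differences. Conditioning on the differences, we get for $s\ge1$
\[
\|P_sv\|_\infty\le\|v\|_\infty\sup_\theta\PP[T>s]\sum_{n\equiv2\ (6)}e^{-n^2s/3}\le Ce^{-(\beta+4/3)s}\|v\|_\infty .
\]
By \eqref{mart} and \eqref{round}, $h_{t+1}=P_1h_t+v_t$ with $\|v_t\|_\infty\le Ce^{-\alpha_1t}$. By (b), both $h_t$ and $v_t$ have the symmetry above. Since $\beta+4/3>\alpha_1$, iteration gives $\|h_t\|_\infty\le Ce^{-\alpha_1t}$. Together with \eqref{round} this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decay}]
Fix $\alpha_1\in(\alpha,7/6)$ and large constants $\Lambda,\Lambda'$. For all large $R$,
\[
M_3(\Lambda'R,\Lambda\Lambda'R)\le C\Lambda'^{-\alpha_1}M(R),
\]
with $C$ independent of $\Lambda$ and $\Lambda'$. Indeed, otherwise a subsequence of rescaled counterexamples converges, with limiting conformal radius at least $\Lambda'/2$. This contradicts Lemma \ref{wind} or (c).

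Combining this with Lemma \ref{three}, we see that $u(R)=R^\alpha M(R)$ satisfies
\[
u(\Lambda\Lambda'R)\le C\Lambda^\alpha\Lambda'^{\alpha-\alpha_1}u(R)+C\Lambda^{\alpha-7/6}u(\Lambda'R)
\]
for all large $R$. Choose first $\Lambda$ and then $\Lambda'$ so that both coefficients are at most $1/2$. Then $u$ is bounded, and \eqref{fM} completes the proof.
\end{proof}

\end{document}
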